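\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\li}{\langle}
\newcommand{\re}{\rangle}
\newcommand{\Ei}{\mathcal E}
\newcommand{\Ni}{\mathcal N}
\newcommand{\Bi}{\mathcal B}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\begin{document}

\title{Interface tightness and an invariance principle\\ for shocks in finite range exclusion processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We study one-dimensional exclusion processes with a finite range kernel of positive mean, started with density $\la$ on the left and density $\rho>\la$ on the right. We prove that the shock between the two densities stays sharp on the lattice scale: its width has exponential tails, uniformly in time. Seen from a second class particle, the process converges to a stationary travelling wave. After diffusive rescaling, this particle and both boundaries of the shock converge to the same Brownian motion. On the line of the shock, the local limit is the even mixture of the two equilibria. These statements are classical for nearest-neighbor jumps, where the proofs use that particles cannot jump over each other. We replace this property by an exponential estimate which confines sparse perturbations of equilibrium to the characteristic direction.
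\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Statement of the results}

The exclusion process with kernel $p$ is the Markov process on $\{0,1\}^\Z$ with generator
\begin{equation}\label{gen}
Gf(\eta)=\sum_{x,y}p(y-x)\eta(x)\big(1-\eta(y)\big)\big\{f(\eta^{xy})-f(\eta)\big\},
\end{equation}
where $\eta^{xy}$ is $\eta$ with the values at $x$ and $y$ exchanged. Here $p$ is a probability measure on $\Z\setminus\{0\}$, and we assume:
\begin{enumerate}
\item for each $k\neq0$, one of $k$ and $-k$ is a finite sum of elements of the support of $p$;
\item $p$ has finite range, i.e., $p(z)=0$ for $|z|>r$;
\item $\mu:=\sum_zzp(z)>0$.
\end{enumerate}
Condition (i) holds if $p$ is irreducible, and also if $p(1)>0$.

Attach to each ordered pair $(x,y)$ an independent Poisson clock of rate $p(y-x)$. When it rings, a particle at $x$ moves to $y$ if $y$ is empty. All processes below use the same clocks. This coupling preserves the coordinatewise order. The product measures $\nu_u$ with density $u\in[0,1]$ are invariant and carry the current
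\[
j(u):=\mu u(1-u).
\]

Fix $0\leq\la<\rho\leq1$. Let $U_x$ $(x\neq0)$ be independent and uniform on $[0,1]$, and put
\[
\al_0(x):=1_{\{U_x<\la\}},\quad \be_0(x):=1_{\{U_x<\rho\}}\quad(x\neq0),\qquad \al_0(0):=0,\quad\be_0(0):=1.
\]
Let $\eta^-_0$ and $\eta^+_0$ agree with $\al_0$ on $x<0$ and with $\be_0$ on $x>0$, and let $\eta_0^-(0)=0$, $\eta_0^+(0)=1$. Then $\al_t\leq\eta^-_t\leq\eta^+_t\leq\be_t$ for all $t$. The configurations $\eta^\pm_t$ differ at a single site $Q_t$, the position of the \emph{second class particle}. The \emph{left and right boundaries} of the shock are
\[
L_t:=\min\{x:\eta^+_t(x)\neq\al_t(x)\},\qquad R_t:=\max\{x:\eta^-_t(x)\neq\be_t(x)\}.
\]
Thus $L_t\leq Q_t\leq R_t$. To the left of $L_t$ both $\eta^\pm_t$ coincide with the process of density $\la$, and to the right of $R_t$ they coincide with the process of density $\rho$. Our main result is the following.

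\begin{theorem}[Interface tightness]\label{T:tight}
There are constants $C<\infty$ and $c>0$ such that
\[
\P[R_t-L_t>\ell]\leq Ce^{-c\ell}\qquad(t,\ell\geq0).
\]
\end{theorem}

Write $(T_x\eta)(y):=\eta(x+y)$. The process $T_{Q_t}\eta^-_t$ seen from the second class particle is itself Markov.

\begin{theorem}[Microscopic travelling wave]\label{T:wave}
As $t\to\infty$, the law of $T_{Q_t}\eta^-_t$ converges weakly to a law $\pi$. This law is invariant for the process seen from the second class particle, and
\[
T_x\pi\Rightarrow\nu_\la\quad(x\to-\infty),\qquad T_x\pi\Rightarrow\nu_\rho\quad(x\to+\infty).
\]
\end{theorem}

The speed and the diffusion coefficient of the shock are
\[
v:=\frac{j(\rho)-j(\la)}{\rho-\la}=\mu(1-\la-\rho),\qquad
\sigma^2:=\mu\,\frac{\la(1-\la)+\rho(1-\rho)}{\rho-\la}.
\]

\begin{theorem}[Invariance principle]\label{T:inv}
Let $B$ be a centered Brownian motion with $\E[B_t^2]=\sigma^2t$. As $n\to\infty$,
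\[
\Big(\frac{L_{nt}-vnt}{\sqrt n},\frac{Q_{nt}-vnt}{\sqrt n},\frac{R_{nt}-vnt}{\sqrt n}\Big)_{t\geq0}\Longrightarrow(B_t,B_t,B_t)_{t\geq0}
\]
on the Skorohod space $\mathcal D([0,\infty),\R^3)$.
\end{theorem}

\begin{corollary}[Local limit at the shock]\label{C:mix}
Assume $\sigma>0$. Let $\eta_0$ have the product law with density $\la$ on $x<0$ and $\rho$ on $x\geq0$. For each $a\in\R$, the law of $T_{\lfloor vt+a\sqrt t\rfloor}\eta_t$ converges weakly to
\[
\P[B_1>a]\,\nu_\la+\P[B_1<a]\,\nu_\rho\qquad(t\to\infty).
\]
In particular, if $\la+\rho=1$ and $\la>0$, then the law of $\eta_t$ converges to $\frac12\nu_\la+\frac12\nu_\rho$.
\end{corollary}

\subsection{Main idea of the proof}

Color the sites where $\al_t$ and $\be_t$ differ: black if the shock process has a particle there, white otherwise. Initially all black sites lie to the right of all white sites. Long jumps destroy this order, and we have to show that the disorder stays bounded. We measure it from the \emph{weighted midpoint} $X_t$, the colored site at which the number of black sites on the left balances the number of white sites on the right. The point $X_t$ is determined by $\al$ and $\be$ alone, and their law seen from $X_t$ is a Palm measure. The shock therefore cannot seek out atypical parts of its surroundings.

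Suppose that the shock has width at most $n$. We show that after a time of order $n$ its width is at most $n/2$, except with probability exponentially small in $n$. This takes two steps.

First, a comparison of height functions shows that after a time of order $n$ at most $\delta n$ sites lie on the wrong side of $X_t$, for any fixed $\delta>0$. This is a hydrodynamic statement. It cannot locate the last few misplaced sites.

Second, we show that \emph{every} perturbation of $\nu_u$ at no more than $\delta n$ sites travels with the characteristic speed $j'(u)$, simultaneously over all choices of the sites. Since $j'(\la)>v>j'(\rho)$, the remaining misplaced sites are all carried back into the shock. This step is the new ingredient. It comes from a weighted $L^2$ estimate in which each Fourier coefficient is weighted according to the rightmost point of its index set.

Applying the contraction on dyadic scales as the observation time approaches gives Theorem~\ref{T:tight}. The other results then follow from the behavior of $X_t$.

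\subsection{Discussion and open problems}

The starting point of this paper is the invariance principle of Sun, Swart and Yu \cite{SSY21} for weakly biased voter models with general kernels. They deduce it from a limit theorem for the weighted midpoint together with interface tightness, a notion due to Cox and Durrett \cite{CD95} which they had established for biased models in \cite{SSY19}. See \cite{SSY24} for the subsequent convergence to the Brownian net. We keep this division of the problem. For voter models, the two phases are constant configurations, and tightness comes from an exact formula for the drift of the number of inversions. Here both phases fluctuate, and we know of no such formula that gives tightness.

For nearest-neighbor kernels, shocks are well understood; see \cite[Part~III]{Lig99}. The case $\la=0$ was treated in \cite{Wic85,DKPS89}. Andjel, Bramson and Liggett \cite{ABL88} proved the limit $\frac12\nu_\la+\frac12\nu_\rho$. Ferrari, Kipnis and Saada \cite{FKS91} constructed the microscopic wave, and Ferrari \cite{Fer92} showed that a second class particle locates it. Ferrari and Fontes \cite{FF94a,FF94b} found the Gaussian fluctuations and the constant $\sigma^2$. The stationary profile was computed in \cite{DLS97}. These arguments rely on the preserved order of particles, on comparison with reversible blocking measures, or on exact solutions.

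For general kernels, Liggett \cite{Lig77} found the limit law at the origin away from the shock line $\la+\rho=1$. Rezakhanlou proved the hydrodynamic limit \cite{Rez91} and a law of large numbers for second class particles \cite{Rez95}, and Bahadoran and Mountford \cite{BaM06} proved local equilibrium away from shocks. The closest result to Theorem~\ref{T:tight} is that of Bramson and Mountford \cite{BM02}, who constructed stationary blocking measures for finite range kernels. This is interface tightness in the case $(\la,\rho)=(0,1)$, where the two phases are again constant. To our knowledge, Theorems~\ref{T:tight}--\ref{T:inv} and Corollary~\ref{C:mix} are new for general finite range kernels at all other pairs $(\la,\rho)$.

Several tools are borrowed, although we prove the versions that we need. Coloring the sites between two equilibria and using a Palm measure goes back to \cite{FKS91}. The annihilation of discrepancies is Liggett's coupling method \cite{Lig76}. Lemma~\ref{L:stab} is a form of the macroscopic stability of \cite{BM02}, used for hydrodynamics in \cite{BGRS10}. The variance identity \eqref{var} and its use for shocks follow \cite{FF94a,FF94b}. Fourier expansions of the generator were used in \cite{LY97,QV07}, and exponential weights are Davies' method \cite{Dav87}.

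We do not treat kernels of infinite range. A moment condition is then needed: by \cite{BLM02}, no stationary blocking measure exists if $\sum_{z<0}z^2p(z)=\infty$. It would be interesting to know whether finiteness of this sum suffices for all $\la<\rho$, and whether Theorem~\ref{T:tight} extends to attractive conservative systems without product invariant measures.

Subsection~\ref{S:mid} introduces the weighted midpoint. Subsection~\ref{S:tight} derives Theorem~\ref{T:tight} from two lemmas, which are proved in Subsections~\ref{S:sparse} and~\ref{S:height}. The remaining results are proved in Subsections~\ref{S:wave} and~\ref{S:inv}. Three standard facts are placed in the appendix.

\section{Proofs}

Initial states are always independent of the clocks. Constants $C,c$ may depend on $p,\la,\rho$ and on the parameters fixed in the statement at hand. An event depending on a large scale $n$ holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability at most $Ce^{-cn}$. This property is preserved when we intersect polynomially many events with common constants. Throughout, $V$ is the propagation speed of Lemma~\ref{L:speed}.

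\subsection{The weighted midpoint}\label{S:mid}

A \emph{height function} of a process $\eta_t$ is a function $H_t(x)$ with $H_t(x)-H_t(x-1)=\eta_t(x)$, where $H_t(x)$ decreases by one when a particle jumps from $(-\infty,x]$ to $(x,\infty)$ and increases by one at a jump in the other direction. It is unique up to an additive constant. For a process of density $u$, we normalize $H_0(0)=0$ and write
\[
\hat H_t(x):=H_t(x)-ux+j(u)t.
\]

Call a random pair $\al_0\leq\be_0$ \emph{admissible} if $\be_0(0)-\al_0(0)=1$ and the laws of $\al_0$ and $\be_0$ are bounded above, as measures, by $(\rho-\la)^{-1}\nu_\la$ and $(\rho-\la)^{-1}\nu_\rho$. These bounds persist in time. Define
\begin{equation}\label{D}
D_t(x):=H^\be_t(x)-H^\al_t(x)=(\rho-\la)(x-vt)+\hat H^\be_t(x)-\hat H^\al_t(x).
\end{equation}
This function is nondecreasing in $x$ and tends to $\pm\infty$ as $x\to\pm\infty$. Set
\[
X_t:=\min\{x:D_t(x)\geq0\}.
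\]
Then $X_0=0$, $D_t(X_t)=0$, and $\al_t,\be_t$ differ at $X_t$.

Let $\mathcal M$ be the set of translation invariant laws of pairs $\al\leq\be$ with marginals $\nu_\la$ and $\nu_\rho$. For $m\in\mathcal M$, let $m_t\in\mathcal M$ be its evolution at time $t$, and let $m^0$ be $m$ conditioned on $\be(0)-\al(0)=1$. Since this event has probability $\rho-\la$, a pair with law $m^0$ is admissible. The pair in the introduction is of this form.

\begin{lemma}[The midpoint process]\label{L:mid}
For every admissible pair,
\begin{equation}\label{Xtail}
\P[|X_s-vs|>a]\leq C\exp\Big(-\frac{ca^2}{1+s+a}\Big)\qquad(s,a\geq0).
\end{equation}
If $(\al_0,\be_0)$ has law $m^0$ with $m\in\mathcal M$, then $T_{X_t}(\al_t,\be_t)$ has law $(m_t)^0$. In that case \eqref{Xtail} also holds for $X_{t+s}-X_t$, uniformly in $t$.
\end{lemma}

\begin{proof}
We have $X_s>x$ if and only if $D_s(x)<0$. Hence \eqref{Xtail} follows from \eqref{D} and Lemma~\ref{L:equil}.

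For the second claim, start from $m$ and write $\xi_t=\be_t-\al_t$. The map $x\mapsto X_t(x):=\min\{y:D_t(y)\geq D_0(x)\}$ is a bijection from $\{\xi_0=1\}$ to $\{\xi_t=1\}$ that commutes with translations. For bounded $F$ we therefore have
\[
\E\big[\xi_0(0)F(T_{X_t(0)}(\al_t,\be_t))\big]
=\sum_y\E\big[\xi_0(-y)1_{\{X_t(-y)=0\}}F(\al_t,\be_t)\big]
=\E\big[\xi_t(0)F(\al_t,\be_t)\big].
\]
The last claim follows by restarting the pair at $(X_t,t)$.
\end{proof}

Now let $\al_0\leq\eta_0\leq\be_0$. Call $x$ \emph{black} at time $t$ if $\eta_t(x)>\al_t(x)$, and \emph{white} if $\eta_t(x)<\be_t(x)$. Let $b_t(x)$ count the black sites in $(-\infty,x]$ and let $w_t(x)$ count the white sites in $(x,\infty)$. We assume that these are finite at time zero, so that they stay finite. Both $H^\al+b$ and $H^\be+w$ are height functions of $\eta$. Therefore
\begin{equation}\label{iota}
H^\al_t(x)+b_t(x)=H^\be_t(x)+w_t(x)+\iota
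\end{equation}
with $\iota$ independent of $x$ and $t$. In particular $b_t(X_t)=w_t(X_t)+\iota$, which explains the name weighted midpoint. We call $\eta$ \emph{balanced} if $\iota\in\{0,1\}$. The processes $\eta^-$ and $\eta^+$ have $\iota=0$ and $\iota=1$.

Let $W_t$ be the largest distance from $X_t$ to a black site on its left or a white site on its right, with $W_t=0$ if there is no such site.

\subsection{Interface tightness}\label{S:tight}

The two steps described in the introduction are the following lemmas. Put $t_*:=12/(\mu(\rho-\la)^2)$.

\begin{lemma}[Few misplaced sites]\label{L:few}
Fix $t\geq t_*$ and $\delta>0$. For every admissible pair and balanced $\eta$,
\[
\P\big[W_0\leq n,\ b_{tn}(X_{tn})>\delta n\big]\leq Ce^{-cn}.
\]
\end{lemma}

\begin{lemma}[Sparse perturbations]\label{L:sparse}
Fix $u\in[0,1)$ and $\eps,M>0$, and let $\al_0$ have law $\nu_u$. For $A\subset\Z$, let $\al^A$ be the process started from $\al_0\vee1_A$. There is a $\delta>0$ such that the following holds w.o.p.\ in $\tau$. For all nonempty $A\subset[-M\tau,M\tau]$ with $|A|\leq\delta\tau$,
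\[
\al^A_\tau(x)=\al_\tau(x)\qquad\text{for all }x<\min A+(j'(u)-\eps)\tau.
\]
\end{lemma}

\begin{proposition}[Contraction of the width]\label{P:contr}
There are constants $M_1,M_2$ such that for every admissible pair, every balanced $\eta$ and all real $n\geq1$,
\begin{align}
\P[W_0\leq n,\ W_{M_1n}>n/2]&\leq Ce^{-cn},\label{contr}\\
\P[W_0\leq n,\ W_t>M_2n]&\leq Ce^{-cn}\qquad(t\leq2M_1n).\label{crude}
\end{align}
\end{proposition}

\begin{proof}
Given $M_1$, the bound \eqref{crude} follows from Lemma~\ref{L:speed} and \eqref{Xtail}.

The map $\eta(x)\mapsto1-\eta(-x)$ preserves the dynamics. It replaces $(\la,\rho)$ by $(1-\rho,1-\la)$, exchanges the colors, and sends $X_t$ to $-X_t$ and $\iota$ to $1-\iota$. Our $M_1$ will depend only on $p$ and $\rho-\la$. For \eqref{contr} it therefore suffices to control the black sites.

Set
\[
\eps:=\frac{j'(\la)-v}4=\frac{\mu(\rho-\la)}4,\qquad
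\tau:=\frac n{2(V+\mu+\eps)},\qquad t_k:=t_*n+k\tau.
\]
Let $C_0:=2+(V+\mu)t_*$ and $K:=\lceil C_0n/(2\eps\tau)\rceil$. Neither $K$ nor $M_1:=t_K/n$ depends on $n$. Let $A_k$ be the set of black sites to the left of $X_{t_k}$ at time $t_k$. Put $\ell_k:=X_{t_k}-\min A_k$, with $\ell_k:=0$ if $A_k$ is empty.

We work on $\{W_0\leq n\}$ and discard finitely many events of exponentially small probability. By \eqref{Xtail} and Lemma~\ref{L:speed}, we may assume that
\[
|X_{t_k}-vt_k|\leq\eps\tau/2\quad(k\leq K),\qquad \ell_0\leq C_0n.
\]
Choose a constant $M$ such that all intervals $[X_{t_k}-C_0n,X_{t_k}]$ then lie in $[-M\tau,M\tau]$. Let $\delta$ be given by Lemma~\ref{L:sparse} for $u=\la$ and these $\eps,M$. By admissibility, we may assume that the conclusion of that lemma holds for $\al$ on each time interval $[t_k,t_{k+1}]$. By Lemma~\ref{L:few}, we may assume that $|A_k|\leq\delta\tau$ for $k\leq K$.

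Suppose that $\ell_k\leq C_0n$. At time $t_k$, the configurations $\eta_{t_k}$ and $\al_{t_k}\vee1_{A_k}$ agree to the left of $X_{t_k}$. By Lemma~\ref{L:speed}, we may assume that their evolutions agree at time $t_{k+1}$ to the left of $X_{t_k}-V\tau$. Lemma~\ref{L:sparse} covers all sets at once, so it applies to the random set $A_k$. Hence at time $t_{k+1}$ there is no black site to the left of
\[
\min\big\{X_{t_k}-V\tau,\ X_{t_k}-\ell_k+(j'(\la)-\eps)\tau\big\}.
\]
Since $X_{t_{k+1}}\leq X_{t_k}+(v+\eps)\tau$ and $v\leq\mu$, we obtain
\[
\ell_{k+1}\leq\max\{n/2,\ \ell_k-2\eps\tau\}.
\]
By induction, $\ell_k\leq C_0n$ for all $k\leq K$, and $\ell_K\leq n/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:tight}]
We prove slightly more. Let $(\al_0,\be_0)$ have law $m^0$ for any $m\in\mathcal M$. Define $\eta^\pm$ as in the introduction, and let $W^\pm_t$ be their widths. We claim that, uniformly in $m$,
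\begin{equation}\label{Wtail}
\P[W^\pm_t>\ell]\leq Ce^{-c\ell}\qquad(t,\ell\geq0).
\end{equation}
This implies the theorem, because
\begin{equation}\label{sandwich}
X_t-W^+_t\leq L_t\leq Q_t\leq R_t\leq X_t+W^-_t.
\end{equation}

We may assume that $t>0$ and $\ell\geq M_2$. Put $n_k:=2^{-k}t/(2M_1)$ and $s_k:=t-2M_1n_k$, so that $s_0=0$ and $s_{k+1}-s_k=M_1n_k$. By Lemma~\ref{L:mid} and \eqref{iota}, the system restarted at $(X_{s_k},s_k)$ is admissible and balanced. Let $k$ be the first index with $n_k\leq\ell/M_2$. Since $W^\pm_0=0$, the bound \eqref{contr} gives
\[
\P[W^\pm_{s_k}>n_k]\leq\sum_{i<k}Ce^{-cn_i}\leq C'e^{-c\ell/M_2}.
\]
Now apply \eqref{crude} on $[s_k,t]$ with $n=\ell/M_2$.
\end{proof}

\subsection{Propagation along characteristics}\label{S:sparse}

Fix $u\in(0,1)$ and let $\gamma:=\sqrt{u(1-u)}$. The functions
\[
\chi_B:=\prod_{x\in B}\chi_x,\qquad \chi_x(\eta):=\frac{\eta(x)-u}\gamma\qquad(B\subset\Z\text{ finite})
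\]
form an orthonormal basis of $L^2(\nu_u)$. We write $\hat f(B):=\li f,\chi_B\re$, and let $P_t$ be the semigroup of $G$.

\begin{proposition}[Exponential localization]\label{P:cone}
For each $\eps>0$ there is a $\theta>0$, independent of $u$, such that for all $t\geq0$ and all finite nonempty $A,B$,
\begin{align}
|\li\chi_A,P_t\chi_B\re|&\leq\exp\big(-\theta[\min A+(j'(u)-\eps)t-\min B]\big),\label{coneL}\\
|\li\chi_A,P_t\chi_B\re|&\leq\exp\big(-\theta[\max B-\max A-(j'(u)+\eps)t]\big).\label{coneR}
\end{align}
\end{proposition}

\begin{proof}
The proof does not use the sign of $\mu$, and its constants depend only on $p$. Let $p_s(z),p_a(z):=\frac12(p(z)\pm p(-z))$ and $\nabla_{xy}f(\eta):=f(\eta^{xy})-f(\eta)$. Then $G=G_s+G_a$, where
\[
G_s:=\sum_{x<y}p_s(y-x)\nabla_{xy},\qquad
G_a:=\sum_{x<y}p_a(y-x)\big(\eta(x)-\eta(y)\big)\nabla_{xy}.
\]
The adjoint of $G$ is the generator with kernel $p(-\,\cdot\,)$, which is $G_s-G_a$. Thus $G_a$ is antisymmetric.

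For $0<\theta\leq1$, let $\Omega$ be the operator that multiplies $\chi_B$ by $\omega(B):=e^{\theta\max B}$, where $\omega(\emptyset):=0$. Define
\[
\Ni(f):=\sum_B\omega(B)\hat f(B)^2,\qquad
\Ei(f):=\sum_B\omega(B)\sum_{x<y}p_s(y-x)\big(\hat f(B^{xy})-\hat f(B)\big)^2,
\]
where $B^{xy}$ is the image of $B$ under the transposition of $x$ and $y$. We will show that for small $\theta$,
\begin{equation}\label{form}
2\li\Omega f,Gf\re\leq-\theta(j'(u)-\eps)\Ni(f)
\end{equation}
whenever $f=P_t\chi_B$. By finite range, the dependence of such an $f$, and of $Gf$, on the coordinate $x$ decays faster than exponentially in $|x|$ in the supremum norm. This justifies the sums below and the differentiation of $\Ni(P_t\chi_B)$. We omit $f$ from $\Ni$ and $\Ei$.

\medskip\noindent\textbf{The symmetric part.}
We have $\widehat{\nabla_{xy}f}(B)=\hat f(B^{xy})-\hat f(B)$. Symmetrize in $B$ and $B^{xy}$, and use
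\[
(b-a)(\omega'b-\omega a)=\tfrac12(\omega+\omega')(b-a)^2+\tfrac12(\omega'-\omega)(b^2-a^2).
\]
For given $B$, only a bounded number of transpositions with $p_s(y-x)>0$ change $\max B$. Each changes $\omega(B)$ by at most $C\theta\omega(B)$. By Cauchy--Schwarz,
\begin{equation}\label{sym}
\li\Omega f,G_sf\re\leq-\tfrac12\Ei+C\theta\sqrt{\Ei\Ni}.
\end{equation}

\noindent\textbf{Moving the rightmost point.}
Let
\[
g_x:=\sum_{E\subset(-\infty,x)}\hat f(E\cup\{x\})\chi_E,
\]
so that $\Ni=\sum_xe^{\theta x}\|g_x\|^2$. Let $d_x^2$ be the sum of $\hat f(B)^2$ over the sets $B$ with maximum $x$ that also meet $[x-r,x)$, and put $\Bi:=\sum_xe^{\theta x}d_x^2$. We claim that for every integer $K\geq1$,
\begin{equation}\label{hardy}
\Bi\leq\frac{2r}K\Ni+CK\Ei,\qquad
\sum_xe^{\theta x}\|g_{x+z}-g_x\|^2\leq C(\Bi+\Ei)\quad(1\leq z\leq r).
\end{equation}
For the first bound, choose $z_0>0$ with $p_s(z_0)>0$. Given a set $B$ counted in $d_x^2$, let $B_i$ be obtained by moving its maximum to $x+iz_0$. Then
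\[
\hat f(B)^2\leq\frac2K\sum_{i=1}^K\hat f(B_i)^2+2K\sum_{i=1}^K\big(\hat f(B_i)-\hat f(B_{i-1})\big)^2.
\]
We have $\omega(B_i)\geq\omega(B)$. Moreover, a given set equals $B_i$ for at most $r$ pairs $(B,i)$, since the last gap of $B$ has at most $r$ possible values. Summing over $B$ gives the bound.

For the second bound, the sets $E$ that meet $[x,x+z)$ contribute at most $d_{x+z}^2$ to $\|g_{x+z}-g_x\|^2$. Each remaining set contributes $(\hat f(E\cup\{x+z\})-\hat f(E\cup\{x\}))^2$. Write $z$ as a sum of steps from the support of $p_s$, taking the positive steps first. The resulting path from $x$ to $x+z$ stays in $[x,\infty)$ and so avoids $E$. Telescoping along it bounds the weighted sum of these contributions by $C\Ei$.

\medskip\noindent\textbf{The antisymmetric part.}
Let $f_k$ be the conditional expectation of $f$ given the coordinates in $(-\infty,k]$. Then $\Omega f=(e^\theta-1)\sum_ke^{\theta k}(f-f_k)$. By antisymmetry,
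\begin{equation}\label{flux}
\li\Omega f,G_af\re=(e^\theta-1)\sum_ke^{\theta k}\li f-f_k,G_af_k\re.
\end{equation}
In the $k$-th term, only pairs $x\leq k<y$ contribute. For such a pair, $\nabla_{xy}f_k=(\chi_y-\chi_x)\partial_xf_k$, where $\partial_xf_k$ denotes the coefficient of $\chi_x$ in $f_k$. Since $\gamma\chi_y^2=\gamma+(1-2u)\chi_y$, we have
\[
\big(\eta(x)-\eta(y)\big)(\chi_y-\chi_x)
=\big(2\gamma\chi_x-(1-2u)\big)\chi_y+\text{a function of }\eta(x).
\]
The last term does not contribute, and therefore
\[
\li f-f_k,G_af_k\re=\sum_{x\leq k<y}p_a(y-x)\big\li g_y,\big(2\gamma\chi_x-(1-2u)\big)\partial_xf_k\big\re.
\]
In this sum $y-x\leq r$. Every index set occurring in $\chi_x\partial_xf_k$ contains $x$. Also, $\partial_xf_k-g_x$ comes from index sets that contain $x$ and have their maximum in $(x,k]$. Hence
\[
|\li g_y,\chi_x\partial_xf_k\re|\leq d_y\|\partial_xf_k\|,\qquad
\|\partial_xf_k-g_x\|\leq\sum_{x<x'\leq k}d_{x'}.
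\]
Using $\sum_{x\leq k<y}p_a(y-x)=\mu/2$ and $d_x\leq\|g_x\|$, we find
\[
\big|\li f-f_k,G_af_k\re+\tfrac12j'(u)\|g_k\|^2\big|
\leq C\sum_{x,y\in[k-r,k+r]}\|g_x\|\big(d_y+\|g_y-g_k\|\big).
\]
Insert this into \eqref{flux}, apply Cauchy--Schwarz and \eqref{hardy}, and add \eqref{sym}. The result is
\[
\li\Omega f,Gf\re\leq-\tfrac12\Ei+C\theta\sqrt{K\Ei\Ni}
+\theta\big(-\tfrac12j'(u)+CK^{-1/2}+C\theta\big)\Ni.
\]
The first two terms add up to at most $CK\theta^2\Ni$. Taking $K$ large and then $\theta$ small proves \eqref{form}.

\medskip\noindent\textbf{Conclusion.}
By \eqref{form}, $\Ni(P_t\chi_B)\leq e^{-\theta(j'(u)-\eps)t}\omega(B)$. Keeping a single coefficient gives
\[
\li\chi_A,P_t\chi_B\re^2\leq\exp\big(\theta[\max B-\max A-(j'(u)-\eps)t]\big).
\]
The adjoint process is the mirror image of the original one, so $\li\chi_A,P_t\chi_B\re=\li\chi_{-B},P_t\chi_{-A}\re$. This yields \eqref{coneL} with $\theta/2$ in place of $\theta$. Applying \eqref{coneL} to the reflected kernel yields \eqref{coneR}.
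\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:sparse}]
Take $\theta$ from Proposition~\ref{P:cone} for $\eps/2$. For large $\tau$, the number of subsets of $[-(M+V)\tau,(M+V)\tau]$ with at most $\delta\tau$ elements is at most $e^{\psi(\delta)\tau}$, where $\psi(\delta)\to0$ as $\delta\to0$.

Suppose first that $u>0$. The law of $\al_0\vee1_A$ has density $\prod_{y\in A}(1+q\chi_y)$ with respect to $\nu_u$, where $q=\sqrt{(1-u)/u}$. Since $\al^A_\tau\geq\al_\tau$,
\[
\P[\al^A_\tau(x)\neq\al_\tau(x)]=\E[\al^A_\tau(x)]-u
=\gamma\sum_{\emptyset\neq A'\subset A}q^{|A'|}\li\chi_{A'},P_\tau\chi_x\re.
\]
By \eqref{coneL}, the sum of these probabilities over $x<\min A+(j'(u)-\eps)\tau$ is at most $C(1+q)^{|A|}e^{-\theta\eps\tau/2}$. For small $\delta$, a union bound over $A$ finishes the proof.

For $u=0$, let $|A|=|B|$. For positive $u$, the quantity $\li\chi_A,P_\tau\chi_B\re$ is the $\nu_u$-expectation of the iterated difference, in the coordinates of $A$, of $P_\tau\prod_{x\in B}(\eta(x)-u)$. A proper subset of $A$ has too few particles to fill $B$. Hence this quantity tends to $\P[\al^A_\tau=1_B]$ as $u\downarrow0$, where $\al^A_0=1_A$. Since $\theta$ does not depend on $u$, we obtain
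\[
\P[\al^A_\tau=1_B]\leq e^{-\theta\eps\tau/2}\qquad\text{if }\min B<\min A+(j'(0)-\eps)\tau.
\]
By Lemma~\ref{L:speed}, w.o.p.\ all the processes $\al^A$ stay in $[-(M+V)\tau,(M+V)\tau]$. A union bound over the pairs $(A,B)$ finishes this case.
\end{proof}

\subsection{Comparison of height functions}\label{S:height}

A \emph{discrepancy} between two configurations is a site where they differ. It has a sign according to which of the two has the particle. When a clock between two discrepancies of opposite sign rings, both disappear. We call this an \emph{annihilation}. Any other ring moves at most one discrepancy and creates none.

\begin{lemma}[Stability of heights]\label{L:stab}
There are $\theta>0$ and $C<\infty$ with the following property. Let $\Delta_t$ be the difference of height functions of two processes with deterministic initial states and at most $N$ particles each. Then
\[
\E\big[e^{\theta\sup_x\Delta_t(x)}\big]\leq C(1+N)e^{\theta\sup_x\Delta_0(x)}\qquad(t\geq0).
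\]
\end{lemma}

\begin{proof}
For $\theta\leq1$, consider the total variation
\[
\Psi_t:=\theta^{-1}\sum_x\big|e^{\theta\Delta_t(x)}-e^{\theta\Delta_t(x-1)}\big|.
\]
It has one nonzero term for each discrepancy. Each term within distance $r$ of a site $x$ equals $e^{\theta\Delta_t(x)}(1+O(\theta))$. A ring that affects a discrepancy at $x$ has one of three effects.
\begin{itemize}
\item The discrepancy moves without passing one of opposite sign. Then $\Psi$ is unchanged, since $\Delta$ is monotone on the affected interval before and after the move, with the same end values.
\item It passes a discrepancy of opposite sign. Then $\Psi$ changes by at most $C\theta e^{\theta\Delta(x)}$.
\item It is annihilated. Then $\Psi$ loses two terms and, for small $\theta$, decreases by at least $e^{\theta\Delta(x)}$.
\end{itemize}
Let $a_t$ be the total decrease of $\Psi$ through annihilations up to time $t$. Let $e_t$ be the sum of $e^{\theta\Delta_t(x)}$ over the discrepancies $x$ that have an opposite one within distance $r$. Then
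\[
\E[\Psi_t]\leq\Psi_0-\E[a_t]+C\theta\int_0^t\E[e_s]\,ds.
\]
By Lemma~\ref{L:meet}, each $x$ counted in $e_s$ has a probability bounded away from zero of seeing a nearby annihilation during $(s,s+1]$, with $\Delta$ changed only by a bounded amount. Each annihilation is counted for a bounded number of sites $x$. Hence $\E[e_s]\leq C\E[a_{s+1}-a_s]$, with $C$ independent of $\theta$.

Use this bound for $s\leq t-1$, and use $e_s\leq C\Psi_s$ for the remaining times. For small $\theta$ we get
\[
\E[\Psi_t]\leq\Psi_0+\tfrac12\sup_{s\leq t}\E[\Psi_s].
\]
The supremum is finite because there are finitely many particles. Thus $\E[\Psi_t]\leq2\Psi_0\leq CNe^{\theta\sup\Delta_0}$. Finally, $e^{\theta\sup\Delta_t}\leq e^{\theta\Delta_0(-\infty)}+\theta\Psi_t$.
\end{proof}

\begin{lemma}[Comparison with a line]\label{L:line}
Fix $\eps>0$. Uniformly in $u\in[0,1]$ and in deterministic initial height functions with $H_0(x)\leq ux$ for $|x|\leq V\tau$,
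\[
\P\big[H_\tau(0)>-j(u)\tau+\eps\tau\big]\leq Ce^{-c\tau}.
\]
\end{lemma}

\begin{proof}
Let $H'$ be the height function of a process started from $\nu_u$. Remove from both initial states all particles outside $(-V\tau,V\tau)$, keeping the heights at the origin. By Lemma~\ref{L:speed}, w.o.p.\ this changes neither $H_\tau(0)$ nor $H'_\tau(0)$.

By Lemma~\ref{L:equil}, w.o.p.\ the difference $\Delta$ of the modified heights satisfies $\sup\Delta_0\leq\eps\tau/3$. Lemma~\ref{L:stab} and Markov's inequality then give $H_\tau(0)\leq H'_\tau(0)+2\eps\tau/3$ w.o.p. By Lemma~\ref{L:equil} again, $H'_\tau(0)\leq-j(u)\tau+\eps\tau/3$ w.o.p.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:few}]
Let $H:=H^\al+b$ be the height function of $\eta$, and let $\bar u:=(\la+\rho)/2$. We use the barrier
\[
\Phi(x,s):=\max\big\{\la x-j(\la)s,\ \rho x-j(\rho)s,\ \bar ux-j(\bar u)s+3\big\}.
\]
Since $j(\bar u)-\frac12(j(\la)+j(\rho))=\mu(\rho-\la)^2/4$, the third term is at most the average of the first two when $s\geq t_*$. The first two terms agree at $x=vs$. Therefore
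\begin{equation}\label{vertex}
\Phi(vt,t)=\la vt-j(\la)t.
\end{equation}

Let $\Phi^h$ be a mollification of $\Phi$ on $\R^2$ at scale $h\in(0,1)$. Then $|\Phi^h-\Phi|\leq Ch$, the second derivatives of $\Phi^h$ are at most $C/h$ in absolute value, and $\partial_x\Phi^h\in[\la,\rho]$. Almost everywhere $\partial_s\Phi+j(\partial_x\Phi)=0$. As $j$ is concave, Jensen's inequality gives
\begin{equation}\label{super}
\partial_s\Phi^h+j(\partial_x\Phi^h)\geq0.
\end{equation}

Divide $[0,tn]$ into $k$ steps of length $\tau=tn/k$. We claim that on $\{W_0\leq n\}$, w.o.p.\ for all $0\leq i\leq k$,
\begin{equation}\label{barrier}
H_{i\tau}(x)\leq n\Phi^h\Big(\frac xn,\frac{i\tau}n\Big)+C_1\Big(h+\frac i{hk^2}\Big)n
\qquad\text{for }|x|\leq(\mu t+1)n+(k-i)V\tau,
\end{equation}
where $C_1$ does not depend on $h$ or $k$.

At time zero, $H_0=H^\al_0$ on $x<-n$, and $H_0\leq H^\be_0+1$ on $x>n$ by \eqref{iota}. In between, $H_0\leq2n+1$ and $\Phi(x/n,0)\geq2$. So the case $i=0$ follows from Lemma~\ref{L:equil}.

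For the induction step, fix $x$ in the next window and put $u=\partial_x\Phi^h(x/n,i\tau/n)$. Within distance $V\tau$ of $x$, the right-hand side of \eqref{barrier} exceeds its tangent line at $x$ by at most $Cn/(hk^2)$. Condition on the past and apply Lemma~\ref{L:line} with $\eps=1/k$. W.o.p., $H_{(i+1)\tau}(x)$ is then at most the right-hand side of \eqref{barrier} plus $-j(u)\tau+Cn/(hk^2)$. By \eqref{super} and Taylor's formula in time, this proves \eqref{barrier} for $i+1$, provided $C_1$ is large enough.

Finally, w.o.p.\ $|X_{tn}-vtn|\leq hn$ and $|\hat H^\al_{tn}(x)|\leq hn$ for $|x|\leq(\mu t+1)n$. Together with \eqref{vertex} and \eqref{barrier}, this gives
\[
b_{tn}(X_{tn})=H_{tn}(X_{tn})-H^\al_{tn}(X_{tn})\leq C\Big(h+\frac1{hk}\Big)n,
\]
with $C$ independent of $h$ and $k$. Choose $h$ small and then $k$ large.
\end{proof}

This completes the proof of Theorem~\ref{T:tight}.

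\subsection{Convergence to the travelling wave}\label{S:wave}

\begin{proof}[Proof of Theorem~\ref{T:wave}]
Let $m\in\mathcal M$ be the product coupling, so that $(\al_0,\be_0)$ has law $m^0$.

\medskip\noindent\textbf{Convergence of the pair.}
Consider two processes whose joint law is translation invariant and whose marginals are both $\nu_u$. Let $q_t$ be the density of their discrepancies. It is nonincreasing and drops through annihilations. By Lemma~\ref{L:meet}, the probability that $[1,k]$ contains discrepancies of both signs at time $t$ is at most $C_k(q_t-q_{t+1})$. If it does not, then the number of discrepancies in $[1,k]$ is the absolute difference of the two particle numbers there. Thus
\[
q_t\leq C_k(q_t-q_{t+1})+k^{-1/2}.
\]
Averaging over integer times gives $q_t\leq C_k/\lfloor t\rfloor+k^{-1/2}$, uniformly over the joint law.

Apply this to both coordinates of two pairs started independently from $m$ and $m_s$. It shows that $m_t$ and $m_{t+s}$ are close for large $t$, uniformly in $s$. Hence $m_t$ converges weakly, and so does $(m_t)^0$.

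\medskip\noindent\textbf{Loss of memory of the colors.}
At time $t$, start new processes $\tilde\eta^\pm$ that equal $\al_t$ to the left of $X_t$ and $\be_t$ to the right of $X_t$, with values $0$ for $\tilde\eta^-$ and $1$ for $\tilde\eta^+$ at $X_t$. By Lemma~\ref{L:mid}, they too satisfy \eqref{Wtail}.

The processes $\eta^-$ and $\tilde\eta^-$ have the same $\iota$ in \eqref{iota}, so they have equally many discrepancies of each sign. By \eqref{Wtail}, the expected number of these at time $t$ is at most $C$. At any later time, they all lie within distance $k$ of $X$ except with probability $Ce^{-ck}$. If they do and some remain, then by Lemma~\ref{L:meet} an annihilation occurs in the next unit of time with probability at least $c_{2k}$. Summing over $N$ units of time, we get
\[
\P[\eta^-_{t+N}\neq\tilde\eta^-_{t+N}]\leq\frac C{c_{2k}N}+Ce^{-ck}.
\]
The same holds for $\eta^+$. So both pairs agree at time $t+N$ with a probability that tends to one as $N\to\infty$, uniformly in $t$.

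By finite range, the process seen from the second class particle is Feller. The law of $T_{X_t}\tilde\eta^-_t$ is a continuous image of $(m_t)^0$. For fixed $N$, the law at time $t+N$ of the restarted process, seen from its second class particle, therefore converges as $t\to\infty$. Letting $N\to\infty$, we conclude that the law of $T_{Q_t}\eta^-_t$ converges. Its limit $\pi$ is invariant by the Feller property.

\medskip\noindent\textbf{Behavior at infinity.}
On $\{W^+_t\vee W^-_t\leq k\}$ we have $|Q_t-X_t|\leq k$, and $\eta^-_t=\al_t$ to the left of $Q_t-2k$. By Lemma~\ref{L:mid}, the law of $T_{Q_t}\eta^-_t$ restricted to the coordinates in $(-\infty,-2k)$ is thus the sum of a measure bounded by $(2k+1)(\rho-\la)^{-1}\nu_\la$ and a measure of mass at most $Ce^{-ck}$. By compactness, $\pi$ has a decomposition of the same kind.

For bounded $f$ and local $g$, we have $\nu_\la(f\cdot g\circ T_x)\to\nu_\la(f)\nu_\la(g)$ as $x\to-\infty$. Letting $x\to-\infty$ and then $k\to\infty$ gives $T_x\pi\Rightarrow\nu_\la$. The other side is the same.
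\end{proof}

\subsection{The invariance principle}\label{S:inv}

\begin{lemma}[Transport of fluctuations]\label{L:trans}
For a process started from $\nu_u$,
\[
\sup_y\E\big[\big(\hat H_t(y)-\hat H_0(y-\lfloor j'(u)t\rfloor)\big)^2\big]=o(t)\qquad(t\to\infty).
\]
\end{lemma}

\begin{proof}
We may assume that $0<u<1$, since otherwise $\hat H=0$. Let $Z_t$ be the position of a second class particle started at the origin in $\nu_u$. Then $\P[Z_t=x]=\li\chi_0,P_t\chi_x\re$. With $k=\lfloor j'(u)t\rfloor$, Proposition~\ref{P:cone} gives $\E|Z_t-k|=o(t)$.

The sequence $Y(y):=\hat H_t(y)-\hat H_0(y-k)$ is centered, square integrable, stationary and ergodic. It suffices to prove that
\begin{equation}\label{var}
\E[Y(0)^2]=u(1-u)\,\E|Z_t-k|.
\end{equation}
Let $\phi(x):=(1+x/N)^+1_{\{x\leq0\}}$. Summation by parts gives
\[
Y(0)-\frac1N\sum_{y=-N}^{-1}Y(y)=\sum_x\phi(x)\big(\eta_t(x)-u\big)-\sum_x\phi(x+k)\big(\eta_0(x)-u\big).
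\]
The right-hand side has variance $u(1-u)\sum_x\E[(\phi(x+Z_t)-\phi(x+k))^2]$. Let $N\to\infty$ and use the mean ergodic theorem on the left to obtain \eqref{var}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:inv}]
Let $\kappa:=\mu(\rho-\la)=j'(\la)-v=v-j'(\rho)$ and
\[
S(s):=\sum_{0<|x|\leq s}\big(\eta^-_0(x)-\E[\eta^-_0(x)]\big).
\]
By \eqref{D}, admissibility and Lemma~\ref{L:trans}, for each fixed $a\in\R$,
\[
D_t\big(\lfloor vt+a\sqrt t\rfloor\big)=(\rho-\la)a\sqrt t+S(\kappa t)+o(\sqrt t)
\]
in probability. Since $D_t$ is monotone, applying this on a fine grid of values $a$ yields
\[
X_t-vt=-\frac{S(\kappa t)}{\rho-\la}+o(\sqrt t)
\]
in probability. The process $S$ is a centered random walk with variance $\la(1-\la)+\rho(1-\rho)$ per step. Hence the finite dimensional distributions of $(X_{nt}-vnt)/\sqrt n$ converge to those of $B$.

Lemma~\ref{L:mid} gives $\E[(X_{t+s}-X_t-vs)^4]\leq Cs^2$ for $s\geq1$. By Kolmogorov's criterion, the linear interpolation of $X$ between integer times therefore converges to $B$ as a process, after the same rescaling.

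The boundary $L$ jumps to the left at rate at most $2r$ and by at most $r$. The same holds for the jumps of $R$ to the right. By \eqref{Wtail} and \eqref{sandwich}, the largest distance of $L_t$, $Q_t$ or $R_t$ from $X_k$ during $t\in[k,k+1]$ thus has exponential tails, uniformly in $k$. Its maximum over $O(n)$ values of $k$ is $O(\log n)$ in probability. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:mix}]
We may take $\eta=\eta^+$ with probability $\rho$ and $\eta=\eta^-$ otherwise. It suffices to test against increasing local functions $g$. The law of $T_x\eta_0$ increases stochastically in $x$, so $x\mapsto\E[g(T_x\eta_t)]$ is nondecreasing. Its value at $y=\lfloor vt+a\sqrt t\rfloor$ therefore lies between its averages over $(y-k,y]$ and $[y,y+k)$.

Fix $k$. By Theorem~\ref{T:inv}, all coordinates involved lie to the left of $L_t$ with limiting probability $\P[B_1>a]$, and to the right of $R_t$ with limiting probability $\P[B_1<a]$. On these events we may replace $\eta_t$ by $\al_t$ and by $\be_t$, respectively. By admissibility, the averages of $g(T_x\al_t)$ and $g(T_x\be_t)$ over $k$ consecutive sites are within $C/\sqrt k$ of $\nu_\la(g)$ and $\nu_\rho(g)$ in $L^1$. Let $t\to\infty$ and then $k\to\infty$.
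\end{proof}

\appendix

\section{Appendix}

\subsection{Finite speed of propagation}

\begin{lemma}[Finite speed]\label{L:speed}
There are constants $V\geq1$ and $C$ such that for each $x\in\Z$ and $\tau\geq1$, the following holds with probability at least $1-Ce^{-\tau}$, for all initial states at once. Processes that initially agree on $(-\infty,x)$ agree on $(-\infty,x-V\tau]$ throughout $[0,\tau]$, and likewise on the right. Moreover, $H_\tau(x)-H_0(x)$ depends on the initial state only through its values in $(x-V\tau,x+V\tau)$.
\end{lemma}

\begin{proof}
Call $x_0,\ldots,x_k$ a chain if clocks between consecutive sites, in either direction, ring at increasing times in $[0,\tau]$. The expected number of chains with $k$ steps that start, or end, at a given site is $(2\tau)^k/k!$. If the claim fails, then some chain that starts or ends in $[x-r,x+r]$ has at least $V\tau/r-1$ steps. Take $V$ large.
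\end{proof}

\subsection{Heights in equilibrium}

\begin{lemma}[Concentration of heights]\label{L:equil}
For a process started from $\nu_u$, uniformly in $u\in[0,1]$,
\[
\P[|\hat H_t(x)|>a]\leq C\exp\Big(-\frac{ca^2}{1+t+|x|+a}\Big)\qquad(a,t\geq0,\ x\in\Z).
\]
\end{lemma}

\begin{proof}
Let $N=\lceil1+t+|x|\rceil$. It suffices to show that $\E[e^{z\hat H_t(x)}]\leq e^{Cz^2N}$ for $|z|\leq1$. Put $\bar H_s:=N^{-1}\sum_{y=1}^N\hat H_s(y)$. Then
\[
\hat H_t(x)=\big(\hat H_t(x)-\bar H_t\big)+\bar H_0+M_t-\frac1N\int_0^t\sum_{y=1}^N\big(J_y(\eta_s)-j(u)\big)\,ds.
\]
Here $J_y$ is the net rate of jumps across the bond $(y,y+1)$, a bounded local function with mean $j(u)$, and $M$ is a compensated jump martingale.

The first two terms are sums of $O(N)$ independent centered variables bounded by one. The martingale has jumps of size at most $r/N$, at total rate $O(N)$. By Jensen's inequality in time and stationarity, exponential moments of the last term are bounded by those of $(t/N)\sum_y(j(u)-J_y)$ under $\nu_u$. This is a sum of $N$ bounded, centered, finitely dependent variables. Each of the four terms thus satisfies the required bound for $|z|\leq4$, and H\"older's inequality completes the proof.
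\end{proof}

\subsection{Annihilation of discrepancies}

\begin{lemma}[Nearby discrepancies annihilate]\label{L:meet}
For each $k$ there are $k'<\infty$ and $c_k>0$ with the following property. Suppose that at time $t$ two processes have opposite discrepancies at $x$ and $y$, where $|x-y|\leq k$. Then, with conditional probability at least $c_k$, at most $k'$ rings involve a site within distance $k'+r$ of $x$ during $(t,t+1]$, and one of them causes an annihilation within distance $k'$ of $x$.
\end{lemma}

\begin{proof}
By assumption (i), there is a self-avoiding path $x_0,\ldots,x_l$ of bounded length from one of the two sites to the other, with $p(x_{i+1}-x_i)>0$. We show by induction on $l$ that a bounded sequence of rings along the path produces an annihilation. For $l=1$ a single ring suffices.

If an interior site is a discrepancy, it is opposite to one of the endpoints, and we use the shorter path. Otherwise each interior site is empty in both processes or occupied in both. If some interior site is empty, let $x_i$ be the first. Ringing $(x_{i-1},x_i),\ldots,(x_0,x_1)$ in this order moves the discrepancy from $x_0$ to $x_1$. If all interior sites are occupied, ringing $(x_{l-1},x_l)$ moves the discrepancy from $x_l$ to $x_{l-1}$. In both cases the path becomes shorter.

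With probability bounded away from zero, exactly this sequence of rings occurs in the prescribed window during $(t,t+1]$.
\end{proof}

\end{document}
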